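# Near-Optimal Approximate Reconstruction of Graphs from Subgraph Counts

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-deck of a graph records how often each $k$-vertex graph occurs in it as an induced subgraph. We determine, up to logarithmic factors, how accurately these counts describe an arbitrary graph. Two $n$-vertex graphs with the same $k$-deck differ, after relabelling, in $O(n^2(\log n)^{28}/k)$ edges, and a difference of order $n^2/k$ does occur. Arguments that treat the deck as a random sample cannot go below order $n^2/\sqrt k$. Our proof uses the exactness of the counts, through low-degree polynomials that concentrate on a single histogram.

## 1 Introduction

Subgraph counts are a standard summary of a network, and the reconstruction problem asks how much they retain. The *$k$-deck* of a graph is the multiset of its unlabelled $k$-vertex induced subgraphs, called *cards*. The Kelly–Ulam conjecture asserts that the $(n-1)$-deck determines every graph on $n\ge3$ vertices, and Kelly (1957) raised the same question for smaller cards.

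Small cards do not determine a graph exactly. For every $\alpha<1$ there are arbitrarily large non-isomorphic graphs with the same $\lfloor\alpha n\rfloor$-deck (Nýdl, 1992). This leaves the quantitative problem of how different two such graphs can be. Let $\operatorname{ed}(G,G')$ be the least number of edge insertions and deletions that make $G$ isomorphic to $G'$, and define
$$\Delta(n,k)=\max\{\operatorname{ed}(G,G'):\ G,G'\text{ have }n\text{ vertices and the same }k\text{-deck}\}.$$

**Contributions.** We show that $\Delta(n,k)$ equals $n^2/k$ up to a polylogarithmic factor, for all $k\le n/3840$. The upper bound (Theorem 3.1) is the new result, and it holds for every $k\le n$. It has the following consequences.

- Cards of polylogarithmic order determine every graph up to $o(n^2)$ edges.
- For fixed $0<\alpha<1$, we have $\Delta(n,\lfloor n^\alpha\rfloor)=n^{2-\alpha+o(1)}$.
- Cards of order $\alpha n$ determine every graph up to $O_\alpha(n(\log n)^{28})$ edges.

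The main tool is a family of polynomials on the probability simplex (Theorem 3.4). They decay exponentially in the $\ell_1$ distance from a prescribed point, on any prescribed finite set of histograms.

**Literature review.** Kostochka and West (2020) survey exact reconstruction from small cards. Müller (1976) treated almost all graphs, and Groenland et al. (2021) treated trees, connectedness and degree sequences.

For approximate reconstruction of all graphs, the best earlier bound we know comes from property testing. Fischer and Matsliah (2008) test isomorphism to a known graph with $\widetilde O(\sqrt n)$ queries. By Goldreich and Trevisan (2003), cards of order $\widetilde O_\varepsilon(\sqrt n)$ therefore determine a graph up to $\varepsilon n^2$ edges. The inverse counting lemma (Borgs et al., 2008) bounds only the weaker cut distance, at rate $1/\sqrt{\log k}$. Grohe (2024) surveys the relations between edit distance and measures of similarity based on counting.

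The closest work is that of Dahan, Grohe, Neuen and Novotný (2026). They prove that the Weisfeiler–Leman algorithm of dimension $O(\varepsilon^{-1}\log n)$ distinguishes graphs at edit distance at least $\varepsilon n^2$. They also construct $k$-dimensionally equivalent graphs at distance of order $n^2/k$. A later preprint (arXiv:2612.11574) obtains quadratic distance in logarithmic dimension.

Equivalence in dimension $k$ means equal homomorphism counts from all graphs of treewidth at most $k$, of any order (Dvořák, 2010). Equal $k$-decks give this only for graphs with at most $k$ vertices. Hence those lower bounds apply to decks, but the upper bound does not. Theorem 3.1 obtains the same guarantee from the weaker hypothesis, up to logarithms.

Several ingredients of our proof have precedents.

- Classifying vertices by their adjacency to a small sample appears in Arora, Frieze and Kaplan (2002) and in Fischer and Matsliah (2008).
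- Our statistics are the labelled quantum graphs of Lovász (2012).
- Fast decreasing polynomials of one variable were studied by Ivanov and Totik (1990). Polynomials with a peak were applied to decks of words by Krasikov and Roditty (1997).
- We use an entropy increment in the spirit of Tao (2006), and conditioning on a few samples as in Raghavendra and Tan (2012).

**Structure.** Section 2 introduces the statistics that a deck determines. Section 3 states the results and describes the construction. Section 4 discusses what remains open. The appendices contain the proofs and technical lemmas.

**Notations.** Logarithms are natural, and constants in $O(\cdot)$ are absolute. We put $\Lambda=\lceil\log n\rceil$ and $\gamma=1/(20\Lambda)$. We write $G(u,v)\in\{0,1\}$ for adjacency, with $G(u,u)=0$. The *mass* of a vertex set $E$ is $\mathrm m(E)=|E|/n$, and its *defect* is $1-\mathrm m(E)$. The *difference set* $D(u,v)$ consists of the vertices adjacent to exactly one of $u$ and $v$, and $d(u,v)=\mathrm m(D(u,v))$. The *trace* of $v$ on a tuple $A$ is $\operatorname{tr}_A(v)=(G(v,a))_{a\in A}$.

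## 2 Anchored Subgraph Statistics

Fix $n$-vertex graphs $G,G'$ on disjoint vertex sets $V,V'$. Let $\Omega_t=V^t\sqcup V'^t$. The entries of $X\in\Omega_t$ are called *anchors* and may repeat. The set $\Omega_0$ has two elements, one for each graph. The *pattern* of a tuple is the matrix of adjacencies between its entries.

A *statistic of degree $s$* is a function on $\Omega_t$ of the form
$$P(X)=\mathbb E_S\,F(\text{pattern of }(X,S)),$$
where $F$ is any real function and $S$ consists of $s$ independent uniform vertices of the graph containing $X$. Degrees add under multiplication. A nonnegative, nonzero statistic defines a probability measure $\mu\propto P$ on $\Omega_t$.

By double counting, the $k$-deck determines all smaller decks. It therefore determines the number of tuples of length at most $k$ with a given pattern. So if $G$ and $G'$ have the same $k$-deck, then
$$\sum_{X\in V^t}P(X)=\sum_{X\in V'^t}P(X)\qquad\text{whenever }t+s\le k. \tag{1}$$

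A *labelling* $c$ is a rule that assigns a label to a vertex as a function of its trace on specified anchor positions. At each $X$ it partitions the graph containing $X$ into *cells*. Its *histogram* $y_X(c)$ is the vector of cell masses, indexed by labels. A polynomial of degree $s$ in $y_X(c)$ is a statistic of degree $s$.

We measure the quality of a labelling in two ways. First, a set $W$ is *$\rho$-tight* if
$$\sum_{v\in W}d(u,v)\le\rho|W|\qquad\text{for every }u\in W.$$
Such a set has diameter at most $2\rho$. A *$\rho$-core* of $c$ at $X$ is a vertex set whose intersection with each cell is $\rho$-tight.

Second, let $H_X$ denote entropy for a uniform vertex of the graph containing $X$. The *gain* of $c$ is
$$g_X(c,\rho)=\max_A\big\{H_X(\operatorname{tr}_A\mid c)-\rho|A|\big\}\ \ge 0,$$
where $A$ ranges over all tuples in that graph, including the empty tuple. A small gain means that a few further anchors cannot split the cells by much.

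## 3 Methodology and Theory

**Theorem 3.1.** *There is an absolute constant $C$ such that, for all $n\ge2$ and $1\le k\le n$,*
$$\Delta(n,k)\le C(\log n)^{28}\,\frac{n^2}{k}.$$

**Theorem 3.2.** *For $1\le k\le n/3840$, we have $\Delta(n,k)\ge10^{-7}n^2/k$.*

The order of magnitude in Theorem 3.2 is already implied by Dahan et al. (2026). We include a short proof that covers every $n$. It uses the standard encoding of linear equations by graphs (Cai, Fürer and Immerman, 1992; Feige et al., 1996).

**Remark 3.3 (Comparison with sampling).** Let $k\le n/2$. Take cliques on about $n/2$ and $n/2+an/\sqrt k$ vertices, each padded with isolated vertices. Their random $k$-cards have laws at total variation distance $O(a)$, while their edit distance has order $an^2/\sqrt k$. So Theorem 3.1 cannot follow from an argument that tolerates a small constant error in the law of a card.

### 3.1 One scale: localizing a histogram

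Suppose that anchors in $G$ produce a histogram $x$. To find anchors in $G'$ with a similar histogram, we apply (1) to a polynomial that is large at $x$ and small away from $x$.

**Theorem 3.4.** *Let $n\ge3$ and $T\ge1$. Let $x,y^1,\dots,y^N$ be probability vectors on a finite set, with entries in $\frac1n\mathbb Z$. There is a polynomial $Q$ of degree $O(\Lambda^2T)$, nonnegative on probability vectors, such that $Q(x)=1$ and*
$$Q(y)\le(3N)^{5\Lambda}e^{-T\|y-x\|_1}\qquad\text{for }y\in\{y^1,\dots,y^N\}.$$

With $t$ anchors there are at most $2n^t$ histograms. Accuracy $\delta$ thus costs degree about $t/\delta$, up to logarithms, and the number of labels plays no role.

### 3.2 All scales: a hierarchy of labellings

Let $w=4^J$ with $J\ge1$, and put
$$w_j=w/4^j,\qquad r_j=1/w_j,\qquad \varepsilon_j=\Lambda^{16}4^{-j}.$$
Cells of diameter $r_j$ require about $w_j$ anchors. Misplacing mass $4^{-j}$ within distance $r_j$ changes a fraction of order $1/w$ of the adjacencies. We therefore need accuracy about $4^{-j}$ at scale $j$, and every scale costs degree about $w$.

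The difficulty is that reweighting biases the anchors. The favoured anchors may have the right histogram and yet fail to separate distant vertices. We proceed from the finest scale to the coarsest. At each stage we choose a new target tuple and repair all remaining labellings, as outlined in Algorithm 1.

> **Algorithm 1 (stage $j$).**
> 1. Choose a target tuple and extra anchors that maximize log-probability plus an entropy bonus.
> 2. Refine the labellings at scales $j,\dots,J$ so that all their cells are tight at the target.
> 3. Multiply the current statistic by a polynomial from Theorem 3.4 and by the tightness tests of Lemma B.2.

The tests control tightness except for adjacencies to a small set of vertices. The entropy bonus keeps the gain small, so that this set can affect only a small mass of vertices.

**Theorem 3.5.** *Let $n$ be sufficiently large, let $\Lambda^{10}w\le n$, and let $G,G'$ be any $n$-vertex graphs. There exist:*

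- *a nonnegative, nonzero statistic $P$ of degree $O(\Lambda^9w)$ on $\Omega_t$, with $t\le\Lambda^4w$;*
- *labellings $K_1,\dots,K_J$, where $K_j$ uses at most $2\Lambda^4w_j$ anchors;*
- *probability vectors $x_j$ and maps $\varphi_j$ between label sets.*

*With probability at least $1-1/n$, a tuple $X\sim\mu\propto P$ satisfies the following for every $j$.*

*(a) $\|y_X(K_j)-x_j\|_1\le\varepsilon_j$.*

*(b) There is a set of defect at most $\varepsilon_j$ in which any two vertices with the same $K_j$-label are at distance at most $6r_j$.*

*(c) If $j<J$, then $K_{j+1}=\varphi_j\circ K_j$ outside a set of mass at most $\varepsilon_j$.*

To deduce Theorem 3.1, we couple random samples from the two graphs so that they have the same pattern. This shows that equal labels carry nearly equal adjacencies. We then match vertices greedily, using the finest labels first.

## 4 Discussion

Theorems 3.1 and 3.2 determine the worst-case accuracy of the $k$-deck up to a polylogarithmic factor. We have not optimized the exponent $28$, and the exact power of the logarithm remains open. The examples in arXiv:2612.11574 show that the logarithmic factor cannot be removed entirely.

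The proof is existential and gives no efficient reconstruction algorithm. It also does not decide the Kelly–Ulam conjecture, which concerns zero error. The corresponding trade-off for hypergraphs is a natural next question.

## A Proofs

### Proof of Theorem 3.1

Let $G,G'$ have the same $k$-deck. We may assume that $n$ is large and $k\ge4\Lambda^{10}$, since otherwise the bound is trivial. Let $w=4^J$ be the largest power of $4$ with $\Lambda^{10}w\le k$, so that $J\le\Lambda$. Apply Theorem 3.5.

**(Step 1: coupling the graphs.)** Put $q=\Lambda^6w$ and $p_j=10\Lambda w_j$, so that $q\ge2p_1$. By (1), $\mu$ gives mass $1/2$ to each graph. Draw $X$ from $\mu$ conditioned on $V^t$, and independently draw $S=(s_1,\dots,s_q)$ uniformly from $V^q$. Define $X',S'$ likewise in $G'$.

We have $t+q+\deg P\le k$. Applying (1) to $P$ times the indicator of a pattern shows that $(X,S)$ and $(X',S')$ have the same pattern distribution. Couple them to have the same pattern and to be conditionally independent given it. The pairs $z_a=(s_a,s'_a)$ are then exchangeable given $(X,X')$.

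Let $\mathcal J_j$ record the anchors used by $K_j$ in both graphs, together with $z_1,\dots,z_{p_j}$. Let $\sigma_j$ be the conditional law of $z_q$ given $\mathcal J_j$. It is also the conditional law of each $z_a$ with $a>p_1$. Write $\alpha_j,\alpha'_j$ for its two marginals.

The $s_a$ are independent and uniform, so their mutual informations with $\mathcal J_j$ sum to at most $H(\mathcal J_j)$. Therefore
$$\mathbb E\,\mathrm{KL}(\alpha_j\|\mathrm{unif})\le\frac{H(\mathcal J_j)}{q-p_1}\le\frac{2(2\Lambda^4w_j+p_j)\Lambda}{q/2}\le4^{-j}.$$
The same holds for $\alpha_j'$. By Markov's inequality, with probability at least $3/4$,
$$\mathrm{KL}(\alpha_j\|\mathrm{unif}),\ \mathrm{KL}(\alpha'_j\|\mathrm{unif})\le8J\,4^{-j}\le\varepsilon_j\qquad\text{for all }j. \tag{2}$$

For pairs $z=(u,u')$ and $\bar z=(v,v')$ in $V\times V'$, put
$$e(z,\bar z)=|G(u,v)-G'(u',v')|,$$
and extend $e$ bilinearly to measures. Call $z$ *$j$-consistent* if $e(z,z_a)=0$ for all $a\le p_j$. Since the patterns agree, every pair in the support of $\sigma_j$ is $j$-consistent, and its two vertices have the same $K_j$-label.

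Let $\mathcal E$ be the event that, for some $j$, some $j$-consistent pair $z$ has $\sum_{a\le q}e(z,z_a)>r_jq$. Exchangeability gives
$$\Pr(\mathcal E)\le\sum_jn^2(1-r_j)^{p_j}\le n^{-7}.$$
So with probability $1-o(1)$ we have $\Pr(\mathcal E\mid\mathcal J_i)\le1/n$ for all $i$. For $i\le j$, the $j$-consistency of a fixed pair is determined by $\mathcal J_i$. Averaging over $a>p_1$ then gives
$$e(z,\sigma_i)\le2r_j+1/n\le3r_j\qquad\text{for all }i\le j\text{ and all }j\text{-consistent }z. \tag{3}$$

Fix an outcome for which (2) and (3) hold and both $X$ and $X'$ satisfy (a)–(c).

**(Step 2: representatives of cells.)** Call a vertex *$j$-regular* if it lies in the set from (b) at scale $j$ and satisfies $K_{i+1}=\varphi_i\circ K_i$ for every $j\le i<J$. In each graph, the other vertices have mass at most $3\varepsilon_j$.

Let $\sigma_j^*$ be the restriction of $\sigma_j$ to pairs $(v,v')$ of $j$-regular vertices with $\alpha_j(v)\le4/n$ and $\alpha'_j(v')\le4/n$. This removes mass $O(\varepsilon_j)$. Indeed, Lemma B.1(v) and (2) bound the $\alpha_j$-mass of the irregular vertices by $8\varepsilon_j$. The set $E=\{v:\alpha_j(v)>4/n\}$ satisfies $\alpha_j(E)\le\alpha_j(E)/2+2\varepsilon_j$, so $\alpha_j(E)\le4\varepsilon_j$. The same bounds hold in $G'$.

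Write $y=y_X(K_j)$. Call a label $\tau$ *admissible* if $\sigma_j^*(\tau)\ge y_\tau/4$. If $U$ is the set of other labels, then Lemma B.1(v) gives
$$y(U)/4\ge\sigma_j^*(U)\ge y(U)/2-O(\varepsilon_j).$$
Hence $y(U)=O(\varepsilon_j)$.

**(Step 3: the matching.)** For $j=1,\dots,J$ in turn, and within each admissible $K_j$-label, match as many still unmatched $j$-regular vertices of $G$ as possible to such vertices of $G'$.

By regularity, every pair matched up to round $j$ has equal $K_j$-labels. Thus, within each label, the numbers of unmatched vertices on the two sides differ by exactly the difference of the cell sizes. Within an admissible label, one side has no unmatched $j$-regular vertex left. By (a) and Step 2, the unmatched mass after round $j$ is $O(\varepsilon_j)$.

Let $\pi_j$ put mass $1/n$ on each pair matched in round $j$. Its total mass satisfies $|\pi_j|=O(\varepsilon_{j-1})$, so
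$$\sum_jr_j|\pi_j|=O(J\Lambda^{16}/w). \tag{4}$$

Define $\tilde\pi_j=\sum_\tau\pi_j(\tau)\,\sigma_j^*(\cdot\mid\tau)$. Admissibility gives $\tilde\pi_j\le4\sigma_j^*$. Put $\pi=\sum_j\pi_j$ and $\tilde\pi=\sum_j\tilde\pi_j$. Their marginals are pointwise at most $1/n$ and $16J/n$, respectively.

Suppose that a measure $\nu$ has marginals at most $a/n$. By (b), replacing a pair $z$ of $j$-regular vertices by another such pair with the same label changes $e(z,\nu)$ by at most $12ar_j$. Applying this to each argument of $e$ gives
$$e(\pi,\pi)\le e(\tilde\pi,\tilde\pi)+12(1+16J)\sum_jr_j|\pi_j|.$$
For $i\le j$, (3) gives $e(\tilde\pi_j,\tilde\pi_i)\le12r_j|\pi_j|$. With the symmetry of $e$ and (4), we obtain $e(\pi,\pi)=O(\Lambda^{18}/w)$.

The unmatched mass after the last round is $O(\varepsilon_J)=O(\Lambda^{16}/w)$. Extending the matching arbitrarily to a bijection yields
$$\operatorname{ed}(G,G')=O(\Lambda^{18}n^2/w)=O(\Lambda^{28}n^2/k).\qquad\blacksquare$$

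### Proof of Theorem 3.2

Take six groups of $N=10k$ variables over $\mathbb F_2$. Form $M=120k$ independent random linear forms, each the sum of one uniform variable from every group.

For a given set of $s$ forms to sum to zero, the chosen variables must pair up within every group. This has probability at most $(s/N)^{3s}$. Since
$$\sum_{s=1}^k\Big(\frac{eM}{s}\Big)^s\Big(\frac sN\Big)^{3s}\le\sum_{s\ge1}0.33^s<1,$$
we can fix the forms so that any $k$ of them are linearly independent.

There are $M/2$ variables, and a Hamming ball of radius $M/10$ has at most $2^{0.47M}$ points. Hence there is a right-hand side $b\in\mathbb F_2^M$ for which every assignment violates more than $M/10$ equations.

For a right-hand side $c$, define a graph $H_c$ as follows. Each equation contributes $32$ vertices, one for each satisfying assignment of its six variables. Two vertices are adjacent if they disagree on a variable. Then $H_0$ has an independent set of size $M$, while $H_b$ has independence number at most $0.9M$.

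Replace every vertex by $q=\lfloor n/(32M)\rfloor\ge n/(7680k)$ pairwise nonadjacent twins. Add $n_0=n-32Mq$ isolated vertices, and call the resulting graphs $G$ and $G'$.

Any set of at most $k$ equations has a solution with right-hand side $b$. Translation by this solution is an isomorphism between the corresponding parts of $G$ and $G'$, and it preserves the equation of each vertex. Grouping $k$-sets by the equations that they meet shows that the $k$-decks agree.

The graph $G$ has an independent set of size $Mq+n_0$. Consider a set of this size in $G'$, and let $f_v$ be the fraction of the twins of $v$ that it contains. Then $\sum_vf_v\ge M$. Select each $v$ independently with probability $f_v$, and delete one endpoint of each selected edge. This gives
$$0.9M\ge M-\sum_{uv\in E(H_b)}f_uf_v.$$
So the set spans at least $0.1Mq^2$ edges, and $\operatorname{ed}(G,G')\ge12kq^2\ge10^{-7}n^2/k$. $\blacksquare$

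### Proof of Theorem 3.4

**(Step 1: one random factor.)** Put $\theta=1/(2\Lambda)$. Let $z$ have density $\frac{1+2\theta}2|z|^{2\theta}$ on $[-1,1]$, and define
$$f(u)=\mathbb E\Big|1-\frac{u^2}{z^2}\Big|^\theta=\frac{1+2\theta}{2}\int_{-1}^1|z-u|^\theta|z+u|^\theta\,dz.$$
We claim that if $u\in[-1,n]$, and either $u=0$ or $|u|\ge1/n$, then
$$f(u)\le1+6\min(u^2,1)-\frac{\theta^2}{50}\min(|u|,1). \tag{5}$$

For $u>1$ this follows from $f(u)\le(1+2\theta)n^{2\theta}<6$. For $|u|\le1$, the identity $2ab=a^2+b^2-(a-b)^2$ gives
$$f(u)=\frac{(1+u)^{1+2\theta}+(1-u)^{1+2\theta}}2-\frac{1+2\theta}4\int_{-1}^1\big(|z-u|^\theta-|z+u|^\theta\big)^2dz.$$
The first term is at most $1+u^2$, since $(1\pm u)^{2\theta}\le1\pm2\theta u$.

On the set $|u|/2\le|z|\le|u|$, which has length $|u|$, the larger of $|z\pm u|$ is at least $|u|$ and at least three times the smaller. For $|u|\ge1/n$, the integrand there is at least
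$$|u|^{2\theta}(1-3^{-\theta})^2\ge\theta^2/(4e).$$
This proves (5).

**(Step 2: products of factors.)** For an index $i$ in the support of $x$, let $u_i(y)=y_i/x_i-1$. For each listed $y$, this number satisfies the hypotheses of (5). Draw $i\sim x$, and put $v(y)=\mathbb E\min(u_i^2,1)$. We have
$$\mathbb E\min(|u_i|,1)\ge\sum_i(x_i-y_i)_+=\tfrac12\|y-x\|_1.$$
Also $\mathbb Eu_i\le0$ and $(\sqrt{1+u}-1)^2\ge\min(u^2,1)/6$, so
$$\mathbb E\sqrt{1+u_i}\le1-\tfrac12\mathbb E\big(\sqrt{1+u_i}-1\big)^2\le1-v(y)/12.$$

Let $M=\lceil50T/\theta\rceil$ and $M'=\lceil72M/\theta\rceil$. Using independent copies of $i$ and $z$, set
$$Q_1=\prod_{a=1}^{M}\Big(1-\frac{u_{i_a}^2}{z_a^2}\Big),\qquad Q_2=\prod_{a=1}^{M'}(1+u_{i'_a}).$$
By Markov's inequality and a union bound, some realization satisfies, for all $N$ listed vectors,
$$|Q_1(y)|^\theta\le3Ne^{M(6v(y)-\theta^2\|y-x\|_1/100)},\qquad Q_2(y)^{1/2}\le3Ne^{-M'v(y)/12}.$$

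Take $Q=Q_1^2Q_2$. It is nonnegative on probability vectors, has $Q(x)=1$, and has degree at most $4M+M'=O(\Lambda^2T)$. The total coefficient of $v(y)$ in the exponent is $12M/\theta-M'/6\le0$. Hence
$$Q(y)\le(3N)^{4\Lambda+2}e^{-T\|y-x\|_1}.\qquad\blacksquare$$

### Proof of Theorem 3.5

For $0\le j\le J$, put
$$b_j=\Lambda^{10}w_j,\qquad \beta_j=6b_j/\gamma,\qquad \lambda_j=(1-\gamma)^jw,\qquad \rho_\ell^j=e^{20\gamma j}r_\ell.$$
Since $J\le\Lambda$, we have $w/2\le\lambda_j\le w$ and $r_\ell\le\rho^j_\ell\le3r_\ell$.

At stage $j$ we construct a statistic $P_j$ with measure $\mu_j$, a set $\mathcal C_j$ of tuples, and labellings $c_\ell^j$ for $\max(j,1)\le\ell\le J$. They satisfy the following.

- **(I1)** The labelling $c_\ell^j$ uses at most $j\Lambda^3w_\ell$ anchors.
- **(I2)** $\mu_j(\mathcal C_j)\ge1-e^{-\beta_j}$.
- **(I3)** $\sum_{X\in\mathcal C_j}\mu_j(X)\exp\big(\lambda_j\sum_\ell g_X(c^j_\ell,\rho_\ell^j)\big)\le e^{b_j}$.
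- **(I4)** At every $X\in\mathcal C_j$, each $c_\ell^j$ has a $\rho_\ell^j$-core of defect at most $\Lambda^{13}4^{-j}$.

For $j=0$, use no anchors, $P_0=1$, $\mathcal C_0=\Omega_0$, constant labellings and empty cores. Every gain is at most $\Lambda$, so (I3) holds.

Now let $j\ge1$. All sums and products over $\ell$ below run from $j$ to $J$. Abbreviate $c_\ell=c_\ell^{j-1}$.

**(Step 1: the target.)** Let $I$ be the set of anchor positions used by $c_j,\dots,c_J$. For a tuple $B$ indexed by $I$, in either graph, define
$$\nu(B)=\mu_{j-1}\{X\in\mathcal C_{j-1}:X_I=B\}.$$
Choose $B^*$ with $\nu(B^*)>0$, and tuples $A_\ell^*$ in the same graph, to maximize
$$\Psi(B,A)=\log\nu(B)+\lambda_j\sum_\ell\big[H_B(\operatorname{tr}_{A_\ell}\mid c_\ell)-\rho_\ell^j|A_\ell|\big]. \tag{6}$$
Entropies are at most $\Lambda$, so a maximizer exists and has $|A^*_\ell|\le\Lambda w_\ell$.

Write $\nu^*=\nu(B^*)$ and $h_\ell=H_{B^*}(\operatorname{tr}_{A_\ell^*}\mid c_\ell)$, and put
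$$a=\sum_\ell\big(h_\ell-\rho^j_\ell|A_\ell^*|\big),\qquad a'=\sum_\ell(\rho_\ell^j-\rho_\ell^{j-1})|A_\ell^*|\ \ge\ \gamma\sum_\ell\rho_\ell^j|A_\ell^*|.$$
Compare the maximizer with the most likely $B$ and empty tuples. This gives
$$\log\nu^*+\lambda_ja\ge-\log(4n^{|I|})\ge-b_{j-1}.$$
On the other hand, (I3) at stage $j-1$ gives
$$\log\nu^*+\lambda_{j-1}(a+a')\le b_{j-1}.$$
Subtracting yields $\gamma a+a'\le2b_{j-1}/\lambda_{j-1}$. Consequently
$$\sum_\ell h_\ell\le a+\frac{a'}\gamma\le\frac{4b_{j-1}}{\gamma w},\qquad\log\nu^*\ge-\frac{3b_{j-1}}\gamma=-\frac{\beta_{j-1}}2. \tag{7}$$

**(Step 2: repairing the labellings.)** Fix $\ell$, and write $\rho=\rho_\ell^{j-1}$. We work in the graph containing $B^*$. By Lemma B.1(iv), there is a tuple $F_\ell^*$ of length at most $80\Lambda^2w_\ell$ such that vertices with equal traces on it are at distance at most $\gamma r_\ell\le\gamma\rho$.

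Take the $\rho$-core of $c_\ell$ supplied by (I4). Within each cell $\tau$, keep only the core vertices whose trace on $A_\ell^*$ equals a fixed most frequent trace $a_\tau$ of that cell. Trim the result as in Lemma B.1(iii), and call it $W_\ell$. By Lemma B.1(ii) and (iii),
$$1-\mathrm m(W_\ell)\le\big(\Lambda^{13}4^{-(j-1)}+h_\ell\big)/\gamma. \tag{8}$$

Add new anchor positions $A_\ell,F_\ell$ of the same lengths as $A_\ell^*,F_\ell^*$. Let $Y^*$ consist of $B^*$ and all the tuples $A_\ell^*,F_\ell^*$. Define
$$c_\ell^j(v)=\big(c_\ell(v),\operatorname{tr}_{A_\ell}(v),f(v)\big).$$
Here $f(v)$ is a new symbol $\star$ if the triple $(c_\ell,\operatorname{tr}_{A_\ell},\operatorname{tr}_{F_\ell})(v)$ occurs at $Y^*$ on some vertex of $W_\ell$. Otherwise $f(v)=\operatorname{tr}_{F_\ell}(v)$. This is a fixed rule on traces, and it satisfies (I1).

We claim that *all cells of $c_\ell^j$ at $Y^*$ are $(1+6\gamma)\rho$-tight.* Unstarred cells have diameter at most $\gamma\rho$. A starred cell $\tau^\star$ lies in an old cell $\tau$ and contains $W_\ell\cap\tau$, which has at least $(1-\gamma)|\tau|$ vertices.

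Each $u\in\tau^\star$ is within $\gamma\rho$ of some $u_0\in W_\ell\cap\tau$. The distances from $u_0$ to $W_\ell\cap\tau$ sum to at most $\rho|\tau|$. The remaining vertices of $\tau^\star$ number at most $\gamma|\tau|$ and lie within $3\rho$ of $u_0$. So the average distance from $u$ to $\tau^\star$ is at most
$$\gamma\rho+\frac{(1+3\gamma)\rho}{1-\gamma}\le(1+6\gamma)\rho,$$
as claimed.

Set $K_j=(c_j^j,\dots,c_J^j)$ and $x_j=y_{Y^*}(K_j)$. By (I1), $K_j$ uses at most $2\Lambda^4w_j$ anchors.

Call $(\tau,a_\tau,\star)$ the *default* refinement of $\tau$, choosing $a_\tau$ arbitrarily if the cell is empty at $Y^*$. For $j\ge2$, let $\varphi_{j-1}$ drop the first coordinate of a $K_{j-1}$-label and refine the other coordinates by default. Whether a vertex has a non-default coordinate can be read from its $K_j$-label. By (7) and (8),
$$\text{the labels with a non-default coordinate have }x_j\text{-mass }O(\Lambda^{15}4^{-j}). \tag{9}$$

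**(Step 3: reweighting.)** Let $Y=(B,A,F)$ range over all tuples on the positions used by $K_j$. Their number $N$ satisfies $\log(3N)=O(\Lambda^5w_j)$. Put
$$\delta(Y)=\|y_Y(K_j)-x_j\|_1,\qquad g(Y)=\sum_\ell g_Y(c_\ell^j,\rho_\ell^j).$$

Suppose that $\nu(B)>0$. Append to each $A_\ell$ a tuple $A'_\ell$ that attains $g_Y(c_\ell^j,\rho_\ell^j)$. Since $c_\ell^j$ refines $(c_\ell,\operatorname{tr}_{A_\ell})$, the chain rule and Lemma B.1(i) give
$$H_B(\operatorname{tr}_{A_\ell A_\ell'}\mid c_\ell)\ge h_\ell-2\Lambda\delta(Y)+H_Y(\operatorname{tr}_{A'_\ell}\mid c_\ell^j).$$
Maximality in (6) therefore implies
$$\nu(B)\le\nu^*\exp\big(2\Lambda^2w\,\delta(Y)-\lambda_jg(Y)\big). \tag{10}$$

Apply Theorem 3.4 to $x_j$ and the histograms $y_Y(K_j)$, with $T=3\Lambda^2w$, to obtain $Q$. Apply Lemma B.2 to each $c_\ell^j$, with radius $(1+6\gamma)\rho_\ell^{j-1}$, to obtain $R_\ell$ and $\Theta_\ell$. Define
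$$P_j=P_{j-1}\,Q\prod_\ell R_\ell.$$
This adds $O(\Lambda^8w)$ to the degree. The prefactors in the two results multiply to $\exp(O(\Lambda^9w_j))$. So for large $n$ we have $N\le e^{b_j/2}$ and
$$2^JQ(Y)\prod_\ell R_\ell(Y)\le e^{b_j/2}\,e^{-3\Lambda^2w\delta(Y)}\prod_\ell\Theta_\ell(Y). \tag{11}$$

Let $t'$ be the number of new anchors. The measure $\mu_j$ is obtained by extending $\mu_{j-1}$ with uniform new anchors, multiplying by $Q\prod_\ell R_\ell$, and normalizing. The target alone shows that the normalizing constant is at least $\nu^*n^{-t'}2^{-J}$. In particular, $P_j\ne0$.

Let $\mathcal C^+$ be the set of extensions of tuples in $\mathcal C_{j-1}$. Write $Y$ for the restriction of $X$ to the positions used by $K_j$. Combining (10) and (11), and summing over $Y$, gives
$$\sum_{X\in\mathcal C^+}\mu_j(X)\,\frac{\exp\big(\lambda_jg(Y)+\Lambda^2w\,\delta(Y)\big)}{\prod_\ell\Theta_\ell(Y)}\le e^{b_j}. \tag{12}$$
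Also $n^{t'}\le N$ and $\beta_{j-1}=4\beta_j$. Hence (I2) at stage $j-1$, (7) and (11) give
$$1-\mu_j(\mathcal C^+)\le e^{-\beta_{j-1}}e^{b_j}/\nu^*\le e^{b_j-2\beta_j}.$$

Let $\mathcal C_j$ consist of the $X\in\mathcal C^+$ for which the fraction in (12) is at most $e^{2\beta_j}$. By Markov's inequality,
$$1-\mu_j(\mathcal C_j)\le2e^{b_j-2\beta_j}\le e^{-\beta_j}.$$
This is (I2). Inequality (12) also gives (I3).

**(Step 4: recovering the cores.)** For $X\in\mathcal C_j$ we have
$$g(Y)=O(\Lambda^{11}4^{-j}),\qquad\delta(Y)=O(\Lambda^94^{-j}),\qquad\Theta_\ell(Y)\ge e^{-2\beta_j}. \tag{13}$$
Apply Lemma B.2(ii) with $\beta=2\beta_j$. Twice the radius used there exceeds $\rho_\ell^j$, so the gain in that lemma is at most $g(Y)$. We obtain a core of $c_\ell^j$ with radius
$$(1+8\gamma)(1+6\gamma)\rho_\ell^{j-1}\le\rho_\ell^j$$
and defect $O(\Lambda^{12}4^{-j})$. For large $n$ this proves (I4) and completes the induction.

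Take $P=P_J$. Its degree is $O(J\Lambda^8w)=O(\Lambda^9w)$, and it has at most $\sum_{\ell\ge1}\Lambda^4w_\ell\le\Lambda^4w$ anchors. By (I2), the set $\mathcal C_J$ has probability at least $1-1/n$. Each of its members extends a member of every $\mathcal C_j$. Property (a) follows from (13), property (b) from (I4) with $\ell=j$, and property (c) from (9) and (13). $\blacksquare$

## B Technical Lemmas

**Lemma B.1.** *Let $n\ge3$.*

*(i) Probability vectors $y,y'$ with entries in $\frac1n\mathbb Z$ satisfy $|H(y)-H(y')|\le\Lambda\|y-y'\|_1$.*

*(ii) In each cell of a labelling $c$, fix a most frequent value of another labelling $c'$. The vertices taking other values have total mass at most $H(c'\mid c)$.*

*(iii) To trim a set $W$, remove its intersection with every cell $\tau$ for which $|W\cap\tau|<(1-\gamma)|\tau|$. Trimming multiplies the defect by at most $1/\gamma$.*

*(iv) For every vertex set $E$ and every $a>0$, there is a tuple of length at most $4\Lambda\,\mathrm m(E)/a$ such that vertices $u,v$ with equal traces on it satisfy $\mathrm m(D(u,v)\cap E)\le a$.*

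*(v) If $\mathrm{KL}(p\|p')\le\kappa$, then $p(E)\le2p'(E)+2\kappa$ and $p'(E)\le2p(E)+2\kappa$ for every set $E$.*

*Proof.* (i) The slopes of $-p\log p$ between consecutive multiples of $1/n$ lie in $[-1,\log n]$.

(ii) Apply $1-\max_ip_i\le-\log\max_ip_i\le H(p)$ in each cell.

(iii) Each removed cell satisfies $|\tau|\le|\tau\setminus W|/\gamma$.

(iv) If $\mathrm m(E)\le a$, use the empty tuple. Otherwise draw $\lceil3\Lambda\,\mathrm m(E)/a\rceil$ independent uniform vertices of $E$. A difference set with mass more than $a$ in $E$ is missed with probability at most $n^{-3}$, and there are at most $n^2$ such sets.

(v) Use $(\sqrt{p(E)}-\sqrt{p'(E)})^2\le\sum_i(\sqrt{p_i}-\sqrt{p'_i})^2\le\kappa$. $\blacksquare$

**Lemma B.2.** *Let $n$ be sufficiently large, let $\Lambda^4w\le n$, and let $1/w\le\rho\le3$. Let $c$ be a labelling, and let $\mathcal Y$ be a set of at most $N$ anchor tuples. Suppose that all cells of $c$ are $\rho$-tight at $Y^*\in\mathcal Y$, and put $x=y_{Y^*}(c)$.*

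*There are a statistic $R\ge0$ of degree $O(\Lambda^7w)$, using only the anchors of $c$, and a function $\Theta:\mathcal Y\to(0,1]$ with the following properties.*

*(i) $R(Y^*)\ge1/2$, and $R\le(3N)^{O(\Lambda^3)}\Theta$ on $\mathcal Y$.*

*(ii) If $\beta\ge40\Lambda^2/\rho$ and $\Theta(Y)\ge e^{-\beta}$, then $c$ has a $(1+8\gamma)\rho$-core at $Y$ with defect*
$$O\big(\Lambda\|y_Y(c)-x\|_1+\Lambda\,g_Y(c,2\rho)+\Lambda\beta/w\big).$$

*Proof.* Put $T=\Lambda^4w$ and $L=9\Lambda/\gamma^2=3600\Lambda^3$. For a tuple $S$ of $T$ vertices, let $\mathrm m_S(E)$ be the fraction of its entries that lie in $E$. Define the pseudometrics
$$d_S(u,v)=\mathrm m_S(D(u,v)),\qquad\bar d_S=\min(d_S,3\rho).$$

Fix $Y$, and write $y=y_Y(c)$. For a cell $\tau$, draw independent uniform vertices $u,v_1,\dots,v_L$ from it. Let $\phi_\tau(S)$ be the probability that
$$\frac1L\sum_{a=1}^L\bar d_S(u,v_a)\le(1+2\gamma)\rho. \tag{14}$$
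Put $\phi_\tau(S)=0$ if the cell is empty. For labels $\tau_1,\dots,\tau_T$ in the support of $x$, define
$$R(Y)=\mathbb E_S\prod_{i=1}^T\Big(\frac{y_{\tau_i}}{x_{\tau_i}}\Big)^{L+1}\phi_{\tau_i}(S).$$
The quantity $y_\tau^{L+1}\phi_\tau(S)$ is the probability that $L+1$ uniform vertices all have label $\tau$ and satisfy (14). Thus $R$ is a statistic of degree $T(L+2)$. Finally, set
$$\psi(S)=1-\sum_\tau x_\tau\phi_\tau(S),\qquad\Theta(Y)=\mathbb E_Se^{-T\psi(S)}.$$

**(Step 1: proof of (i).)** At $Y^*$, two vertices in one cell have $d(u,v)\le2\rho$. Bernstein's inequality gives
$$\Pr\big(d_S(u,v)>d(u,v)+\gamma\rho\big)\le e^{-T\gamma^2\rho/5}\le n^{-3}.$$
With probability at least $1-1/n$, no such pair violates this bound. In that case tightness and Hoeffding's inequality give $\phi_\tau(S)\ge1-e^{-2L\gamma^2/9}\ge1-n^{-2}$ for every nonempty cell. Since $T\le n$, we get $R(Y^*)\ge1/2$ for every choice of labels.

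Now draw the $\tau_i$ independently from $x$. Write $R=Z^{L+1}\Phi$, where
$$Z=\prod_i\frac{y_{\tau_i}}{x_{\tau_i}},\qquad\Phi=\mathbb E_S\prod_i\phi_{\tau_i}(S).$$
Then $\mathbb EZ\le1$ and $\mathbb E\Phi=\mathbb E_S(1-\psi(S))^T\le\Theta(Y)$. By Markov's inequality and a union bound, some choice of labels has $Z\le3N$ and $\Phi\le3N\Theta$ throughout $\mathcal Y$. This proves (i).

**(Step 2: an exceptional set of vertices.)** Assume the hypotheses of (ii). Put $\eta=\beta/T$ and $\eta'=32\eta/\gamma^2$. Then
$$\Pr\big(\psi(S)\le2\eta\big)\ge e^{-\beta}-e^{-2\beta}>e^{-3\beta}.$$

There are at most $n^{2/(\gamma\rho)}\le e^\beta$ unions of at most $1/(\gamma\rho)$ difference sets. If such a union $E$ has $\mathrm m(E)\ge\eta'$, the Chernoff bound gives
$$\Pr\big(\mathrm m_S(E)\le\mathrm m(E)/(1+\gamma)\big)\le e^{-T\eta'\gamma^2/8}=e^{-4\beta}.$$
We can therefore fix $S$ with $\psi(S)\le2\eta$ for which none of these events occurs.

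Start with $E=\varnothing$. Whenever a pair $u,v$ violates
$$\mathrm m(D(u,v)\setminus E)\le(1+\gamma)d_S(u,v)+\gamma\rho, \tag{15}$$
add $D(u,v)$ to $E$. The process stops after at most $1/(\gamma\rho)$ steps. It maintains $\mathrm m(E)\ge(1+\gamma)\mathrm m_S(E)$, so the choice of $S$ forces $\mathrm m(E)<\eta'$. At the end, (15) holds for all pairs.

Apply Lemma B.1(iv) to $E$ with $a=\gamma\rho$, obtaining a tuple $A$. Vertices with equal traces on $A$ satisfy
$$d(u,v)\le(1+\gamma)d_S(u,v)+2\gamma\rho. \tag{16}$$
By the definition of the gain,
$$H_Y(\operatorname{tr}_A\mid c)\le g_Y(c,2\rho)+2\rho|A|\le g_Y(c,2\rho)+8\Lambda\eta'/\gamma. \tag{17}$$

**(Step 3: the core.)** Call $u$ *good* if the average of $\bar d_S(u,\cdot)$ over its cell is at most $(1+3\gamma)\rho$. By Hoeffding's inequality, a vertex that is not good satisfies (14) with probability at most $1/2$. So these vertices have mass at most
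$$2\sum_\tau y_\tau(1-\phi_\tau(S))\le4\eta+2\|y-x\|_1.$$
By the triangle inequality, two good vertices in one cell satisfy $\bar d_S(u,v)\le2(1+3\gamma)\rho<3\rho$. For such a pair, $d_S=\bar d_S$.

In each cell, keep the good vertices that have a fixed most frequent trace on $A$. Trim the resulting set and call it $W$. By (16), the average distance from any $u\in W\cap\tau$ to $W\cap\tau$ is at most
$$\frac{(1+\gamma)(1+3\gamma)}{1-\gamma}\rho+2\gamma\rho\le(1+8\gamma)\rho.$$
By Lemma B.1(ii), Lemma B.1(iii) and (17), the defect of $W$ is at most
$$\frac1\gamma\Big(4\eta+2\|y-x\|_1+g_Y(c,2\rho)+\frac{8\Lambda\eta'}\gamma\Big).$$
Substituting $\gamma=1/(20\Lambda)$, $\eta=\beta/(\Lambda^4w)$ and $\eta'=32\eta/\gamma^2$ proves (ii). $\blacksquare$
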